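\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{times}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}

\title[Independent loops on essential manifolds]{Length product of independent loops for essential manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Minkowski's second theorem to closed essential Riemannian manifolds, and in particular to aspherical ones. In dimension $m$ and for unit volume, there is a point at which the successive minima of the fundamental group, defined with cohomological dimension in place of rank, have product at most $(20\sqrt m)^m$. The order $\sqrt m$ is optimal.
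\end{abstract}

\maketitle

This note extends Minkowski's second theorem to arbitrary fundamental groups. Let $(M,g)$ be a closed connected Riemannian manifold of dimension $m\geq 1$ with fundamental group $\Gamma$. We call $M$ \emph{essential} if the map $H^m(\Gamma;A)\to H^m(M;A)$ is non-zero for some $\Gamma$-module $A$. This covers the aspherical manifolds and, taking $A=\Q/\Z$ or $\Z_2$, all the essential manifolds of \cite{Gro83}. Let $\Gamma_x(\lambda)\subset\pi_1(M,x)$ be the subgroup generated by the loops at $x$ of length at most $\lambda$. The \emph{successive minima} at $x$ are
$$
\lambda_k(x):=\min\{\lambda \mid \cd \Gamma_x(\lambda)\geq k\},\qquad k=1,\ldots,m,
$$
where $\cd$ is the cohomological dimension (which is infinite for groups with torsion).

\begin{theorem}\label{th:main}
If $M$ is essential, then
$$
\int_M\frac{dx}{\lambda_1(x)\cdots\lambda_m(x)}\geq (20\sqrt m)^{-m}.
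$$
In particular some point $x\in M$ satisfies
$$
\prod_{k=1}^m\lambda_k(x)\leq (20\sqrt m)^m\cdot\vol(M,g).
$$
\end{theorem}

On a torus $\cd$ is the rank, and the $\lambda_k(x)$ are the lengths of $m$ homologically independent geodesic loops at $x$. By the Minkowski--Hlawka theorem, flat tori already prevent us from replacing $20$ by any number below $1/\sqrt{2\pi e}$. We do not determine the best constant.

F.~Balacheff and S.~Karam \cite{BK16} found on every Riemannian torus $m$ homologically independent closed geodesics with length product at most $m^m\vol$, using the nearly minimal hypersurfaces of L.~Guth \cite{Gut10}. With H.~Parlier \cite{BKP21} they went on to manifolds whose cup product on $H^1(M;\Z_2)$ is suitably non-degenerate. Theorem \ref{th:main} assumes nothing about $H^1$, so it applies for instance to hyperbolic homology spheres, and all its loops have the same base point.

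Replacing each factor by the systole gives back Gromov's isosystolic inequality \cite{Gro83}. For that inequality A.~Nabutovsky \cite{Nab22}, building on P.~Papasoglu \cite{Pap20}, obtained $\sys\leq m\vol^{1/m}$ and recorded the expectation that the true order is $\sqrt m$. Theorem \ref{th:main} reaches this order for the whole product, which can be far larger than $\sys^m$. For example, along the cyclic covers dual to the fiber of a fibered hyperbolic $3$-manifold the systole stays bounded, whereas $\lambda_1\lambda_2\lambda_3$ grows like the volume.

The cup product inequality of \cite{BK16} has an extension of the same kind to arbitrary local coefficients. For a non-zero class $\zeta\in H^1(M;A)=H^1(\Gamma;A)$, let $L(\zeta,x)$ be the least $\lambda$ such that $\zeta$ has non-zero restriction to $\Gamma_x(\lambda)$.

\begin{theorem}\label{th:cup}
Let $A_1,\ldots,A_m$ be $\Gamma$-modules, and let $\zeta_i\in H^1(M;A_i)$ be classes whose cup product is non-zero in $H^m(M;A_1\otimes\cdots\otimes A_m)$. Then
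$$
\int_M\frac{dx}{L(\zeta_1,x)\cdots L(\zeta_m,x)}\geq (20\sqrt m)^{-m}.
$$
\end{theorem}

Behind both results is a property of all closed manifolds. Consider $1$-Lipschitz functions $0<r_1\leq\ldots\leq r_m$ on $M$ such that
\begin{equation}\label{eq:small}
\int_M\frac{dx}{r_1(x)\cdots r_m(x)}\leq (10\sqrt m)^{-m}.
\end{equation}

\begin{theorem}\label{th:width}
If $m\geq 3$ and \eqref{eq:small} holds, then $M$ is covered by open sets $U_1,\ldots,U_m$ such that each component of $U_k$ lies in a ball of the form $B(p,r_k(p))$.
\end{theorem}

When the $r_k$ are equal to one constant, this is a bound on the Urysohn width in terms of the volume, first obtained by Guth \cite{Gut17}; see also \cite{Pap20,Nab22}. Here the $m$ radii may have unrelated sizes and may vary along $M$.

We will derive the three theorems from a version of Theorem \ref{th:width} for chains, which holds in every dimension. Given a finite set $V\subset M$, a \emph{label of type $k$} is a pair $v=(p,k)$ with $p\in V$ and $1\leq k\leq m$. We associate with it
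$$
f_v:=r_k(p)-d(p,\cdot)\qquad\text{and}\qquad B_v:=\{f_v>0\}=B(p,r_k(p)).
$$
Let $N$ be the simplicial complex whose simplices are the sets of labels containing, for every $k$, at most $m-k+1$ labels of type $\geq k$. It has dimension $m-1$. We write $C_*(N)$ for its oriented integral chains. For a metric space $K$, we write $C^\delta_*(K)$ for the integral chains generated by the singular simplices of diameter less than $\delta$. All chain maps are required to preserve augmentations.

\begin{theorem}\label{th:chain}
If \eqref{eq:small} holds, there exist a finite set $V\subset M$, a number $\delta>0$ and a chain map $\varphi:C^\delta_*(M)\to C_*(N)$ such that $f_v\geq\delta$ on $\tau$ whenever $v$ is a vertex of a simplex occurring in $\varphi(\tau)$.
\end{theorem}

Instead of cutting $M$ along hypersurfaces, we map it into a space of probability measures and compare the entropy of a measure with its variance. The Cram\'er--Rao inequality, which here is just Bessel's inequality, controls partial traces of the relevant Hessians. Such traces bound Morse indices, an idea that comes from Andreotti--Frankel \cite{AF59}, Sha \cite{Sha86} and Wu \cite{Wu87}. The passage from covers to loops adapts the argument of R.~Karasev given in \cite{Nab22}, using equivariant nerves as in \cite{LS20}.

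\bigskip

We first explain how Theorem \ref{th:chain} implies the other three. For a singular simplex $\tau$ of diameter less than $\delta$, let $N(\tau)$ be the subcomplex of $N$ spanned by the labels $v$ with $\max_\tau f_v\geq\delta$. Then $\varphi(\tau)$ is a chain in $N(\tau)$, we have $N(\tau')\subset N(\tau)$ for every face $\tau'$ of $\tau$, and $\tau\subset B_v$ for every vertex $v$ of $N(\tau)$.

Let $\rk$ be a function from the subgroups of $\Gamma$ to $\{0,1,\ldots,\infty\}$ which is non-decreasing and invariant under conjugation, with $\rk\{1\}=0$ and $\rk\Gamma\geq m$. Define $\lambda_k(x)$ as above with $\rk$ in place of $\cd$.

\begin{lemma}\label{lem:nerve}
Suppose that $\int_M(\lambda_1\cdots\lambda_m)^{-1}\leq(20\sqrt m)^{-m}$. Then $\Gamma$ acts on a simplicial complex $X$ so that
\begin{itemize}
\item the stabilizer $\Gamma_\Sigma$ of each simplex $\Sigma$ fixes it pointwise, and $\dim\Sigma+\rk\Gamma_\Sigma\leq m-1$;
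\item for every $\Gamma$-module $A$, the map $H^*(\Gamma;A)\to H^*(M;A)$ factors through the equivariant cohomology $H^*_\Gamma(X;A)$.
\end{itemize}
\end{lemma}

\begin{proof}
A minimizing segment from $x$ to $y$ conjugates $\Gamma_x(\lambda)$ into $\Gamma_y(\lambda+2d(x,y))$. So the functions $r_k:=\lambda_k/2$ are $1$-Lipschitz, and Theorem \ref{th:chain} applies to them. If $v=(p,k)$, every loop of $B_v$ at $p$ is homotopic to a product of loops at $p$ shorter than $\lambda_k(p)$, by the usual curve factoring \cite{Gut10}. These short loops represent finitely many classes, so the image of $\pi_1(B_v)$ in $\Gamma$ has rank at most $k-1$.

The vertices of $X$ are the pairs $(v,U)$, where $v$ is a label and $U$ is a component of the preimage of $B_v$ in the universal cover $\widetilde M$. Its simplices are the families $\Sigma=\{(v,U_v)\}_{v\in S}$, where $S$ is a simplex of $N$ and $\bigcap U_v\neq\emptyset$. The action of $\Gamma$ preserves labels, so $\Gamma_\Sigma$ fixes every vertex of $\Sigma$. If $k$ is the least type in $S$, then $\rk\Gamma_\Sigma\leq k-1$ and $\dim\Sigma\leq m-k$.

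A lift $\tilde\tau\subset\widetilde M$ of a small simplex $\tau$ defines a simplicial map $N(\tau)\to X$, by selecting the components which contain $\tilde\tau$. These maps are compatible with passing to faces. Sending $\tilde\tau$ to the image of $\varphi(\tau)$ therefore gives an equivariant chain map from the complex of such lifts to $C_*(X)$. It preserves augmentations, which yields the factorization.
\end{proof}

For Theorem \ref{th:main}, take $\rk=\cd$. If the inequality fails, Lemma \ref{lem:nerve} provides a complex $X$. There is a spectral sequence
$$
E_1^{i,j}=\prod_\Sigma H^j(\Gamma_\Sigma;A)\ \Longrightarrow\ H^{i+j}_\Gamma(X;A),
$$
where $\Sigma$ runs over the orbits of $i$-simplices \cite[Chapter VII]{Bro82}. Its terms with $i+j=m$ vanish. Hence $H^m_\Gamma(X;A)=0$ for all $A$, and $M$ is not essential.

For Theorem \ref{th:cup}, let $\rk H$ be the number of indices $i$ with $\zeta_i|_H\neq0$. The $\lambda_k(x)$ are then the $L(\zeta_i,x)$ in increasing order, and if the inequality fails we again obtain $X$. Let $z_i$ be a cocycle representing $\zeta_i$, and let $E_i$ be the discrete set $A_i$ with the action $\gamma\cdot u=\gamma u+z_i(\gamma)$. A subgroup $H$ fixes a point of $E_i$ if and only if $\zeta_i|_H=0$. So the fixed set of $\Gamma_\Sigma$ in the join $J=E_1*\cdots*E_m$ is a join of at least $\dim\Sigma+1$ non-empty sets, and is $(\dim\Sigma-1)$-connected. We can thus build an equivariant map $X\to J$ skeleton by skeleton. Now $J$ is covered by $m$ invariant open sets, the $i$-th of which retracts equivariantly onto $E_i$, and $\zeta_i$ vanishes in $H^1_\Gamma(E_i;A_i)$. The product of the $\zeta_i$ therefore vanishes in the equivariant cohomology of $J$, hence in that of $X$, hence in the cohomology of $M$. This is a contradiction.

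For Theorem \ref{th:width}, enlarge $V$ and decrease $\delta$ so that every $N(\tau)$ contains a label of each type. By Hall's theorem, a set of labels is a simplex of $N$ exactly when its members can be given distinct colors, a label of type $k$ receiving a color in $\{k,\ldots,m\}$. So $N(\tau)$ is the independence complex of a transversal matroid of rank $m$, and such a complex is $(m-2)$-connected \cite{Bjo92}.

Take an ordered triangulation of $M$ of mesh less than $\delta$. By this connectivity there is a cellular map $\Phi$ from its $(m-1)$-skeleton to $N$ with $\Phi(\tau)\subset N(\tau)$. Likewise there are chains $D(\tau)$ in $N(\tau)$ such that $\varphi-\Phi_\#=\partial D+D\partial$ in degrees at most $m-2$. For an $(m-1)$-simplex $\tau$, the chain $\varphi(\tau)-\Phi_\#(\tau)-D\partial\tau$ is a cycle of $N(\tau)$. As $m\geq3$, the Hurewicz theorem lets us make it zero by changing $\Phi$ inside $\tau$. For an $m$-simplex $\tau$ we then have $\Phi_\#(\partial\tau)=\partial\varphi(\tau)=0$. By the Hurewicz theorem again, $\Phi$ extends to $M$ with $\Phi(\tau)\subset N(\tau)$ for all $\tau$.

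The barycentric coordinate $\Phi_v$ vanishes outside $B_v$. The open sets
$$
\Omega_S:=\Big\{\min_{v\in S}\Phi_v>\max_{v\notin S}\Phi_v\Big\},\qquad S \text{ a simplex of } N,
$$
cover $M$, and those with a given cardinality $|S|$ are pairwise disjoint. If $|S|=m-k+1$, then $S$ contains a label $(p,j)$ with $j\leq k$, so $\Omega_S\subset B(p,r_k(p))$. It suffices to take for $U_k$ the union of these $\Omega_S$.

\bigskip

It remains to prove Theorem \ref{th:chain}, and from now on we assume \eqref{eq:small}. Given a finite set $V\subset M$ with positive weights $w(y)$, let $\Delta$ be the open simplex of probability measures with support $V$. We write $\E_\mu$ and $\Var_\mu$ for mean and variance, and we put
$$
h(\mu):=-\sum_{y\in V}\mu(y)\log\frac{\mu(y)}{w(y)},\qquad Q(\mu):=\sum_{y,y'\in V}d(y,y')\,\mu(y)\mu(y').
$$
The following lemma is the only step of the proof that uses the Riemannian nature of the metric.

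\begin{lemma}\label{lem:gauss}
For every small enough $\sigma_0>0$, one can choose $V$ and $w$ with
\begin{equation}\label{eq:sum}
\sum_{y\in V}\frac{w(y)}{r_1(y)\cdots r_m(y)}\leq(10\sqrt m)^{-m},
\end{equation}
and a continuous map $x\mapsto\mu_x$ from $M$ to $\Delta$, such that
$$
\Var_{\mu_x}f<\sigma_0^2,\qquad \E_{\mu_x}d(x,\cdot)<\sqrt m\,\sigma_0,\qquad h(\mu_x)>m\log(4\sigma_0)
$$
for every $x$ and every $1$-Lipschitz function $f$ on $M$.
\end{lemma}

\begin{proof}
Write $\sigma_0=1.02\,\varepsilon$. Condition the centered Gaussian measure of covariance $\varepsilon^2\,{\rm Id}$ on $T_xM$ to the ball of radius $\sqrt\varepsilon$, and let $\nu_x$ be its image under $\exp_x$. As $\varepsilon\to0$, this ball has probability $1-o(1)$ and $\exp_x$ is $(1+o(1))$-bi-Lipschitz on it, uniformly in $x$. The Gaussian Poincar\'e inequality gives $\Var_{\nu_x}f\leq(1+o(1))\varepsilon^2$. Moreover $\E_{\nu_x}d(x,\cdot)\leq\sqrt m\,\varepsilon$, and the entropy of $\nu_x$ with respect to the Riemannian volume is $m\log(\sqrt{2\pi e}\,\varepsilon)+o(1)$. Note that $\sqrt{2\pi e}>4.13>4\cdot1.02$.

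Partition $M$ into finitely many Borel sets of positive volume and diameter at most $\varepsilon^2$. In each of them pick a point $y$ where $1/(r_1\cdots r_m)$ does not exceed its average over the set, and let $w(y)$ be the volume of the set. This gives \eqref{eq:sum}. Now move the $\nu_x$-mass of each set to its chosen point. The entropy does not decrease, by Jensen's inequality, while the mean and the standard deviation of a $1$-Lipschitz function change by at most $\varepsilon^2$. The resulting measures depend continuously on $x$ and satisfy the three inequalities with a uniform margin. Mixing them with a small multiple of a fixed element of $\Delta$ gives $\mu_x$.
\end{proof}

Set $a:=20\sqrt m$. We fix $\sigma_0$, $V$, $w$ and $\mu_x$ as in the lemma, with $\sigma_0$ so small that
\begin{equation}\label{eq:margin}
\delta_0:=\tfrac12\sqrt{a\sigma_0\min r_1}-\sqrt m\,\sigma_0>0.
\end{equation}
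For a non-empty set $S$ of labels put $f_S:=\min_{v\in S}f_v$. Let $\mathcal L$ be the finite family of $1$-Lipschitz functions consisting of the $f_S$, the $r_k$ and the $d(p,\cdot)$ for $p\in V$. Since $r_k$ is $1$-Lipschitz,
\begin{equation}\label{eq:label}
r_k-2d(p,\cdot)\leq f_{(p,k)}\leq r_k.
\end{equation}

We work in the convex set $\Delta\times(0,\infty)$ with its Euclidean metric. At a point $(\mu,\sigma)$ define
$$
R_k:=\E_\mu r_k,\qquad t_k:=\frac{a\sigma}{R_k},\qquad c_k:=m\log4+\sum_{j<k}\E_\mu\log\frac{r_j}{2a},
$$
with the convention $t_{m+1}:=0$. For $k=1,\ldots,m+1$, let $W_k$ be the open set where
\begin{align}
\Var_\mu f&<\sigma^2\quad\text{for all } f\in\mathcal L,\label{eq:V}\\
Q(\mu)&<2\sqrt m\,\sigma,\label{eq:Q}\\
h(\mu)&>c_k+(m-k+1)\log\sigma-\log(1+t_k).\label{eq:H}
\end{align}
The model for a point of $W_k$ is a Gaussian measure of width $\sigma$ on a flat torus, which has already wrapped around the $k-1$ shortest directions. By Lemma \ref{lem:gauss} and the triangle inequality, $\iota(x):=(\mu_x,\sigma_0)$ defines a continuous map $\iota:M\to W_1$.

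\begin{lemma}\label{lem:nested}
We have $W_k\cap\{t_k\geq1\}\subset W_{k+1}$ for $k\leq m$, and $W_{m+1}$ is empty.
\end{lemma}

\begin{proof}
If $t_k\geq1$, then
$$
\log\frac{\sigma}{1+t_k}=\log\Big(\frac{R_k}{a}\cdot\frac{t_k}{1+t_k}\Big)\geq\log\frac{R_k}{2a}\geq\E_\mu\log\frac{r_k}{2a}.
$$
So \eqref{eq:H} implies $h(\mu)>c_{k+1}+(m-k)\log\sigma$, which proves the inclusion. By Jensen's inequality and \eqref{eq:sum}, every $\mu\in\Delta$ satisfies
$$
h(\mu)-c_{m+1}=\E_\mu\log\frac{(a/2)^m\,w}{\mu\, r_1\cdots r_m}\leq\log\sum_{y\in V}\frac{(10\sqrt m)^m\,w(y)}{r_1(y)\cdots r_m(y)}\leq0,
$$
so \eqref{eq:H} never holds for $k=m+1$.
\end{proof}

For $k\leq m$ and a non-empty set $S$ of labels, define
$$
\beta_k:=\frac12+\frac{k-1}{20m},\qquad \psi_k:=\beta_k\sqrt{a\sigma R_k}=\beta_kR_k\sqrt{t_k},\qquad F^k_S:=\E_\mu f_S-\psi_k.
$$
At stage $k$, the simplex $S$ will be used only where $F^k_S>0$. Note that $0.5\leq\beta_k<0.55$, that $F^{k+1}_S\leq F^k_S$, and that $F^k_S\leq F^k_{S'}$ when $S'\subset S$. Since $R_k$ is affine in $\mu$, the function $F^k_S$ is convex. Also $\partial_\sigma F^k_S<0$.

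Fix $k\leq m$. The set $W_k$ is given by the inequalities $\chi<0$, where $\chi$ runs over the functions
\begin{gather*}
\chi_y:=-\mu(y)\quad(y\in V),\qquad \chi_f:=\Var_\mu f-\sigma^2\quad(f\in\mathcal L),\qquad \chi_Q:=Q-2\sqrt m\,\sigma,\\
\chi_h:=c_k+(m-k+1)\log\sigma-\log(1+t_k)-h.
\end{gather*}
Let $G:=\sum_\chi1/|\chi|$, a smooth function on $W_k$. Its sublevel sets are compact. Indeed, on such a set every $\chi$ stays away from zero, hence so do $\mu(y)$ and $\sigma$. Moreover $a\sigma<\max r_m$ on $W_k$, since otherwise $t_j\geq1$ for all $j\leq m$, which Lemma \ref{lem:nested} excludes. So every compact subset of $W_k$ lies in a compact manifold with boundary $\{G\leq c\}$, where $c$ is a regular value. We call such a manifold a \emph{regular domain} of $W_k$. The next lemma is the heart of the proof.

\begin{lemma}\label{lem:morse}
Let $K$ be a regular domain of $W_k$, let $S$ be a set of labels containing a label of type $k$, and put $F:=F^k_S$. If $\alpha>0$ is a regular value of $F|_{\partial K}$, then
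$$
H^q(K,K\cap\{F\leq\alpha\};\Z)=0\qquad\text{for all } q\geq m-k+1.
$$
\end{lemma}

\begin{proof}
Put $n:=m-k+1$, and drop the index $k$ from $R_k$, $t_k$, $\beta_k$ and $\psi_k$. We use Morse theory on a compact manifold with boundary \cite{Bra74,Lau11} in the following form. Suppose that a function has no critical point and that its restriction to the boundary is Morse. Then its sublevel sets change homotopy type only at the critical points of the restriction where the gradient points inward, and each of these attaches a cell whose dimension is the index of the restriction.

Our function $F$ has no critical point, as $\partial_\sigma F<0$. Consider a point $(\mu,\sigma)\in\partial K$ where
$$
F>0\qquad\text{and}\qquad dF=-\kappa\,dG\quad\text{with }\kappa>0.
$$
There $\partial_\sigma G>0$, and the Hessian of $F|_{\partial K}$ is the restriction of $\nabla^2(F+\kappa G)$ to $\ker dF$. We claim that this form is not negative semi-definite on any $n$-dimensional subspace.

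Write tangent vectors as $(s\mu,u\sigma)$, where $s$ is a function on $V$ with $\E_\mu s=0$ and $u$ is a number. On $\ker dF$ the function $s$ determines $u$. So any $n$-dimensional subspace of $\ker dF$ has a basis $\xi_i=(s_i\mu,u_i\sigma)$ with $s_1,\ldots,s_n$ orthonormal in $L^2(\mu)$. Set $\eta:=\sum_i u_i^2$, and write $\Tr P:=\sum_i\nabla^2P(\xi_i,\xi_i)$ for a smooth function $P$. Bessel's inequality and \eqref{eq:V} give
\begin{equation}\label{eq:bessel}
\sum_{i=1}^n\big(\E_\mu[fs_i]\big)^2\leq\Var_\mu f<\sigma^2\qquad\text{for } f\in\mathcal L.
\end{equation}

We first show that $\eta$ is small. The equation $dF(\xi_i)=0$ reads
$$
u_i=\frac2\psi\,\E_\mu[f_Ss_i]-\frac1R\,\E_\mu[r_ks_i].
$$
Since $F>0$ and $S$ contains a label of type $k$, \eqref{eq:label} gives $\psi<\E_\mu f_S\leq R$. Hence $t<\beta^{-2}\leq4$, and $\sqrt\eta\leq3\sigma/\psi$ by \eqref{eq:bessel}. As $\sigma^2/\psi^2=t/(a\beta)^2\leq t/(100m)$, we obtain
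\begin{equation}\label{eq:eta}
2n\eta+\frac{\sigma^2}{R^2}\leq(18n+1)\frac{\sigma^2}{\psi^2}\leq\frac{19\,t}{100}<\frac t{1+t}.
\end{equation}

Next we check that each function $\chi$ defining $W_k$ satisfies
\begin{equation}\label{eq:trace}
\Tr\chi\geq(1+\eta)\,\sigma\,\partial_\sigma\chi.
\end{equation}
For $\chi_y$ both sides vanish. For $\chi_f$, inequality \eqref{eq:bessel} gives
$$
\Tr\chi_f=-2\sum_i\big(\E_\mu[fs_i]\big)^2-2\eta\sigma^2\geq-2(1+\eta)\sigma^2,
$$
as required. For $\chi_Q$, the Cauchy--Schwarz inequality and \eqref{eq:bessel} applied to $d(y,\cdot)$ give
$$
\Tr\chi_Q=2\sum_y\mu(y)\sum_is_i(y)\,\E_\mu[d(y,\cdot)s_i]\geq-2\sigma\,\E_\mu\Big[\Big(\sum_is_i^2\Big)^{1/2}\Big]\geq-2\sqrt n\,\sigma,
$$
and this is at least $-2(1+\eta)\sqrt m\,\sigma$. Finally write
$$
\chi_h=c_k-h+n\log\sigma+\log R-\log(R+a\sigma).
$$
The first term is affine and the last is convex. We have $\Tr(-h)=\sum_i\E_\mu[s_i^2]=n$, $\Tr\log\sigma=-\eta$ and, by \eqref{eq:bessel}, $\Tr\log R\geq-\sigma^2/R^2$. Using \eqref{eq:eta},
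$$
\Tr\chi_h\geq n-n\eta-\frac{\sigma^2}{R^2}\geq(1+\eta)\Big(n-\frac t{1+t}\Big)=(1+\eta)\,\sigma\,\partial_\sigma\chi_h.
$$
This proves \eqref{eq:trace}. Now $dG=\sum\chi^{-2}d\chi$ and $\nabla^2G=\sum\big(\chi^{-2}\nabla^2\chi+2|\chi|^{-3}d\chi\otimes d\chi\big)$. Since $F$ is convex, it follows that
$$
\Tr(F+\kappa G)\geq\kappa\,(1+\eta)\,\sigma\,\partial_\sigma G>0,
$$
which proves the claim.

Thus index plus nullity is at most $n-1$ at every critical point of $F|_{\partial K}$ in $\{F\geq\alpha\}$ with inward gradient. By compactness, this bound survives $C^2$-small perturbations of $F$. Choose such a perturbation, supported in $\{F>\alpha\}$ and leaving the set $\{F\leq\alpha\}$ unchanged, whose restriction to $\partial K$ is Morse above the level $\alpha$. We conclude that, up to homotopy, $K$ is obtained from $K\cap\{F\leq\alpha\}$ by attaching cells of dimension at most $n-1$.
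\end{proof}

We now build the chain map, starting from the largest radius. Let $N_k$ be the subcomplex of $N$ spanned by the labels of type $\geq k$, so that $N_1=N$ and $N_{m+1}=\emptyset$. Let $N_k^+$ be the join of $N_{k+1}$ with the full simplex on the labels of type $k$. Then $N_k$ is the $(m-k)$-skeleton of $N_k^+$.

Let $K$ be a compact subset of $W_k$ and $\varphi:C^\delta_*(K)\to C_*(N_k^+)$ a chain map. For a simplex $S$, denote by $Z_S(\varphi)$ the closure of the union of the singular simplices $\tau$ such that $S$ occurs in $\varphi(\tau)$. We say that $\varphi$ is \emph{$k$-admissible} if $F^k_S>0$ on $Z_S(\varphi)$ for every $S$. This property is preserved when $\delta$ is decreased or $K$ is replaced by a compact subset.

\begin{lemma}\label{lem:induction}
For $1\leq k\leq m$ and every compact set $K\subset W_k$, there exist $\delta>0$ and a $k$-admissible chain map $C^\delta_*(K)\to C_*(N_k)$.
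\end{lemma}

\begin{proof}
We use descending induction on $k$, and we may assume that $K$ is a regular domain. Write $R=R_k$ and $t=t_k$. We first construct an admissible map into $N_k^+$, and then push it into $N_k$.

By Lemma \ref{lem:nested} and compactness, there is $t_0<1$ such that $K':=K\cap\{t\geq t_0\}$ lies in $W_{k+1}$. If $k=m$ then $K'$ is empty. Otherwise the induction hypothesis gives a $(k+1)$-admissible map $\varphi':C^\delta_*(K')\to C_*(N_{k+1})$. For $p\in V$ let
$$
D_p:=\{(\mu,\sigma)\in K\mid\E_\mu d(p,\cdot)\leq2\sqrt m\,\sigma\}.
$$
Since $Q(\mu)$ is an average of the numbers $\E_\mu d(p,\cdot)$, the interiors of the $D_p$ in $K$ cover $K$ by \eqref{eq:Q}. Decrease $\delta$ until the following hold, where neighborhoods are taken in $K$ and $\tau$ is any simplex of diameter less than $\delta$:
\begin{itemize}
\item the $\delta$-neighborhood of $\tau$ lies in $D_{p(\tau)}$ for some $p(\tau)\in V$;
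\item if $\tau\not\subset K'$, then $t\leq1$ on $\tau$;
\item for every simplex $S$ of $N_{k+1}$, we have $F^{k+1}_S>0$ on the closed $\delta$-neighborhood $Z'_S$ of $Z_S(\varphi')$.
\end{itemize}
Put $v(\tau):=(p(\tau),k)$, and note that $N_k^+$ is a cone with apex $v(\tau)$. Define $\varphi(\tau):=\varphi'(\tau)$ if $\tau\subset K'$. For the other simplices, define $\varphi(\tau)$ by induction on the dimension: it is $v(\tau)$ if $\tau$ is a point, and the cone $v(\tau)*\varphi(\partial\tau)$ otherwise. This gives a chain map $\varphi:C^\delta_*(K)\to C_*(N_k^+)$.

Let us check that $\varphi$ is $k$-admissible. For a simplex $S$ of $N_{k+1}$, we have $Z_S(\varphi)\subset Z_S(\varphi')$ and $F^k_S\geq F^{k+1}_S$. Any other simplex has the form $S\cup T$, where $T$ is a non-empty set of labels of type $k$ and $S$ is either empty or a simplex of $N_{k+1}$. Suppose that it occurs in $\varphi(\tau)$. Then $\tau\not\subset K'$, each element of $T$ equals $v(\tau')$ for some face $\tau'$ of $\tau$, and $S$, if non-empty, occurs in $\varphi'(\tau')$ for some face $\tau'\subset K'$. Hence every point $(\mu,\sigma)$ of $Z_{S\cup T}(\varphi)$ satisfies $t\leq1$, belongs to $D_p$ for all $(p,k)\in T$, and belongs to $Z'_S$ if $S\neq\emptyset$.

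At such a point, for $(p,k)\in T$ and $y\in V$, the triangle inequality gives $d(p,y)\leq2\sqrt m\,\sigma+\E_\mu d(y,\cdot)$. So \eqref{eq:label} and \eqref{eq:Q} imply
$$
\E_\mu f_T\geq R-4\sqrt m\,\sigma-2Q(\mu)>R-8\sqrt m\,\sigma=(1-0.4\,t)R\geq0.6\,R>\psi_k.
$$
This settles the case $S=\emptyset$. If $S\neq\emptyset$, then $\E_\mu f_S>\psi_{k+1}\geq\beta_{k+1}R\sqrt t$. Subtract a positive constant from $f_S$ to get a function $f$ with mean $\beta_{k+1}R\sqrt t$. The function $Y:=f-f_T$ has mean $-b$ with $b>0.6R-0.55R=R/20$, and its variance is less than $4\sigma^2$ by \eqref{eq:V}. Since $\max(Y,0)\leq(Y+b)^2/(4b)$,
$$
\E_\mu\max(Y,0)<\frac{20\,\sigma^2}{R}=\frac{Rt^2}{20m}\leq\frac{R\sqrt t}{20m}.
$$
As $f_{S\cup T}\geq\min(f,f_T)=f-\max(Y,0)$, we conclude that
$$
\E_\mu f_{S\cup T}>\Big(\beta_{k+1}-\frac1{20m}\Big)R\sqrt t=\psi_k.
$$
So $\varphi$ is $k$-admissible.

We now remove the simplices of dimension greater than $m-k$ one at a time. Suppose that a $k$-admissible map $\varphi$ takes its values in a subcomplex $N'$ with $N_k\subsetneq N'\subset N_k^+$. Let $S$ be an oriented simplex of $N'$ of maximal dimension $q$. Then $q\geq m-k+1$, and $S$ contains a label of type $k$ because it is not in $N_{k+1}$. Put $F:=F^k_S$, and choose a regular value $\alpha>0$ of $F|_{\partial K}$ such that $F>\alpha$ on the compact set $Z_S(\varphi)$.

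Let $\omega(\tau)$ be the coefficient of $S$ in $\varphi(\tau)$. Since $N'$ has no simplex of dimension $q+1$, the cochain $\omega$ is a $q$-cocycle. It vanishes on the simplices contained in $\{F\leq\alpha\}$. Small simplices compute relative cohomology, so Lemma \ref{lem:morse} gives $\omega=\theta\circ\partial$ for some $(q-1)$-cochain $\theta$ which also vanishes on the simplices contained in $\{F\leq\alpha\}$. Decrease $\delta$ so that $F\geq\alpha/2$ on every small simplex which meets $\{F>\alpha\}$. Then replace $\varphi(\tau)$ by
$$
\varphi(\tau)-\omega(\tau)\,S\quad\text{if }\dim\tau=q,\qquad\text{and by}\qquad\varphi(\tau)-\theta(\tau)\,\partial S\quad\text{if }\dim\tau=q-1.
$$
The result is a chain map, which preserves augmentations because $q\geq1$, and in which $S$ no longer occurs. The only new occurrences are those of faces $S'$ of $S$, on simplices where $F^k_{S'}\geq F\geq\alpha/2$. So the new map is $k$-admissible and takes its values in $N'\setminus\{S\}$. After finitely many steps we reach $N_k$.
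\end{proof}

To finish, apply Lemma \ref{lem:induction} to the compact set $\iota(M)\subset W_1$. As $\iota$ is uniformly continuous, composing with $\iota$ gives a chain map $\varphi:C^\delta_*(M)\to C_*(N)$ for some $0<\delta\leq\delta_0$. If $S$ occurs in $\varphi(\tau)$, then $F^1_S(\iota(x))>0$ for all $x\in\tau$. By Lemma \ref{lem:gauss} and \eqref{eq:margin}, every $v\in S$ and every $x\in\tau$ therefore satisfy
$$
f_v(x)\geq\E_{\mu_x}f_S-\E_{\mu_x}d(x,\cdot)>\tfrac12\sqrt{a\sigma_0\min r_1}-\sqrt m\,\sigma_0\geq\delta,
$$
and Theorem \ref{th:chain} follows.

\end{document}
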